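\documentclass[12pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand{\e}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\theoremstyle{definition}
\newtheorem{example}{Example}

\begin{document}

\title{On the upper tail of the overlap in mixed $p$-spin models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Gibbs probability that the overlap of two replicas exceeds the Edwards--Anderson parameter by $\delta$, in mixed even $p$-spin models at any temperature and external field. First, we show that the matrix-valued variational problem for two attractively coupled replicas reduces to a scalar Parisi problem. Next, we prove that the overlap responds linearly to a weak coupling unless the model is marginally stable. In the marginal case the susceptibility is infinite, and we compute the constant in the resulting square root law. Finally, throughout the replica symmetry breaking phase of the Sherrington--Kirkpatrick model, we show that the exponential rate of the tail is asymptotic to $2\beta^4(1-m)^2\delta^3/(3(4-m^2))$, where $1-m$ is the mass of the top atom of the Parisi measure. This proves the cubic law predicted by Franz, Parisi and Virasoro in 1992 and identifies its constant. The reduction to a scalar problem rests on an infrared bound for the difference of the two replicas.
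\end{abstract}

\section{Introduction and main results}\label{intro}

At low temperature, the overlap of two samples from the Gibbs measure of a mean field spin glass takes many values, and their limiting law is described by the Parisi measure. The largest of these values is the Edwards--Anderson parameter. We refer to \cite{PanBook,TalBook} for background. This paper is concerned with the cost of pushing the overlap beyond that value.

We begin with the model. For $\sigma,\sigma'\in\{-1,1\}^N$, let $R(\sigma,\sigma')=N^{-1}\sigma\cdot\sigma'$. The Hamiltonian $H_N$ is the centered Gaussian process with
\[
\e H_N(\sigma)H_N(\sigma')=N\xi(R(\sigma,\sigma')),\qquad \xi(t)=\sum_{p\text{ even},\,p\geq2}\beta_p^2t^p,
\]
where $0<\sum_p2^p\beta_p^2<\infty$. The choice $\xi(t)=\beta^2t^2/2$ gives the Sherrington--Kirkpatrick (SK) model. Fix $h\in\R$. The Gibbs measure $G_N$ is proportional to $\exp(H_N(\sigma)+h\sum_i\sigma_i)$, and $F$ is the limit of $N^{-1}$ times the logarithm of its normalizing constant. We write $\la\cdot\ra$ for the average over two independent replicas $\sigma^1,\sigma^2$, and $R$ for their overlap. Our objects of study are
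\begin{equation}\label{eq:ILambda}
I(u)=-\lim_{N\to\infty}\frac1N\log G_N^{\otimes2}(R\geq u),\qquad
\Lambda(\eps)=\lim_{N\to\infty}\frac1N\e\log\la e^{\eps NR}\ra.
\end{equation}
Both limits exist, the first almost surely (Lemma \ref{lem:ldp}). The function $\Lambda$ is convex. We denote its right derivative by $\Lambda'$, and call $\eps>0$ \emph{regular} if $\Lambda$ is differentiable there. As in the physics literature \cite{MPRRZ}, the Edwards--Anderson parameter is the overlap selected by an infinitesimal attraction,
\[
q:=\Lambda'(0)=\max\{u:I(u)=0\}.
\]

Next we recall the Parisi functional. Let $\mathcal B$ be the set of measurable functions $\alpha:[0,1]\to[0,2]$. For $\alpha\in\mathcal B$, let $\Phi_\alpha$ solve
\begin{equation}\label{eq:pde}
\partial_t\Phi=-\frac{\xi''(t)}2\left(\partial_x^2\Phi+\alpha(t)(\partial_x\Phi)^2\right)
\end{equation}
with $\Phi_\alpha(1,x)=\log2\cosh x$. With $W$ a Brownian motion, the associated diffusion is
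\begin{equation}\label{eq:sde}
dX_t=\xi''(t)\alpha(t)\partial_x\Phi(t,X_t)\,dt+\sqrt{\xi''(t)}\,dW_t,\qquad X_0=h.
\end{equation}
Put $\theta(t)=t\xi'(t)-\xi(t)$ and
\[
\PP(\alpha)=\Phi_\alpha(0,h)-\frac12\int_0^1\alpha\theta'\,dt,\qquad
\Gamma_\alpha(t)=\e(\partial_x\Phi_\alpha(t,X_t))^2.
\]
The Parisi formula \cite{Guerra,TalPF} states that $F$ is the minimum of $\PP$ over the distribution functions of probability measures on $[0,1]$. The minimizer is unique \cite{ACunique}. We denote it by $\alpha_P$, the corresponding Parisi measure by $\mu_P$, and the largest point of $\supp\mu_P$ by $q_M$. We abbreviate $\Gamma=\Gamma_{\alpha_P}$. The number $1-\Gamma'(q)$ is a replicon eigenvalue, and the model is called \emph{marginally stable} if it vanishes.

Franz, Parisi and Virasoro \cite{FPV} applied the replica method to two copies of the SK model with constrained overlap, near the critical temperature. Billoire, Franz and Marinari \cite{BFM} refined the computation and compared it with simulations. The picture that emerges can be summarized in three predictions.
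\begin{itemize}
\item[$(P1)$] Two attractively coupled replicas fall into the same state, so that their order parameter is a single function rather than a path of $2\times2$ matrices.
\item[$(P2)$] In a marginally stable phase, $\Lambda'(\eps)-q$ is of order $\sqrt\eps$.
\item[$(P3)$] In such a phase, $I(q+\delta)\sim A\delta^3$. In the SK model, $A$ tends to $1/6$ at the critical point.
\end{itemize}

On the rigorous side, the free energy of constrained replicas is bounded above by Talagrand's two-dimensional version of Guerra's bound \cite{TalPF,TalBook}. Panchenko \cite{PanVec} proved that this bound is sharp when it is optimized over all matrix-valued paths. Ben Arous and Jagannath \cite{BJ} deduced a quenched large deviation principle for the overlap. They also showed that a positive replicon eigenvalue produces a free energy barrier; see \cite{WKChen} for related uses of the two-dimensional bound. More recently, Aronow and Lopatto \cite{AL} identified the limiting overlap law in mixed even $p$-spin models, Du and Huang \cite{DH} studied the overlap of the SK model at its critical point, and Lopatto \cite{Lop1,Lop2} determined the form of the SK Parisi measure. Trial paths in Panchenko's formula bound $I$ only from below. To find $A$ one must control all paths, and to our knowledge $(P1)$--$(P3)$ have remained open.

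Our first result establishes $(P1)$. For $0<\tau\leq1$, let $\mathcal A_\tau$ be the set of $\alpha\in\mathcal B$ that are nondecreasing on $[0,\tau)$ and equal to $1$ on $[\tau,1]$. We will see that $\PP$ has a unique minimizer $\alpha_\tau$ on $\mathcal A_\tau$.

\begin{theorem}\label{thm:scalar}
Let $\eps$ be regular, let $u=\Lambda'(\eps)$, and suppose that $\eps+\xi'(u)<\xi'(1)$. Define $\tau\in(u,1)$ by $\xi'(\tau)=\eps+\xi'(u)$. Then
\[
u=\Gamma_{\alpha_\tau}(\tau)\qquad\text{and}\qquad \Lambda(\eps)=2\PP(\alpha_\tau)-2F+\theta(\tau)-\theta(u).
\]
\end{theorem}

Since $q<1$, the hypothesis holds for all small regular $\eps$. Proposition \ref{prop:rank} gives a scalar formula under the sole assumption $u<1$.

The second result addresses $(P2)$ and $(P3)$ for a general mixture. Let $X$ be the diffusion of $\alpha_P$, set $C=\sech^2X_q$, and when $\xi''(q)>0$ define
\begin{equation}\label{eq:mkappa}
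m=\frac{\xi'''(q)\e C^2+4\xi''(q)^2\e(C^2-C^3)}{2\xi''(q)^2\e C^3},\qquad
\kappa=\frac{(4\xi''(q)^2+\xi'''(q))(1-m)^2}{2(4-m^2)}.
\end{equation}

\begin{theorem}\label{thm:main}
We have $q_M\leq q<1$, $\Gamma(q)=q$ and $\Gamma'(q)\leq1$.
\begin{itemize}
\item[$(i)$] If $\Gamma'(q)<1$, then the ratios $(\Lambda'(\eps)-q)/\eps$ and $I(q+\delta)/\delta^2$ stay between two positive constants as $\eps,\delta\downarrow0$.
\item[$(ii)$] If $\Gamma'(q)=1$, then $\mu_P([0,q))\leq m\leq1$ and
\[
\lim_{\eps\downarrow0}\frac{\eps}{(\Lambda'(\eps)-q)^2}=\kappa.
\]
If moreover $m<1$, then
\[
\lim_{\delta\downarrow0}\frac{I(q+\delta)}{\delta^3}=\frac\kappa3.
\]
\item[$(iii)$] If $q$ is an accumulation point of $\supp\mu_P$, then $\Gamma'(q)=1$ and $m=1-\mu_P(\{q\})$.
\end{itemize}
\end{theorem}

Thus marginal stability, which is defined through the Parisi PDE, is equivalent to a property of the Gibbs measure: the divergence of the susceptibility to a coupling of two replicas. The lower bound on $I$ in $(i)$ is of the kind obtained in \cite{BJ}. We will also see that $q=q_M$ unless $\int_{q_M}^t\xi''(s)(s-\Gamma(s))\,ds$ vanishes for some $t>q_M$. In the marginally stable SK model, neither this degeneracy nor the case $m=1$ can occur.

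\begin{theorem}\label{thm:SK}
Consider the SK model with $h\geq0$, and suppose that $\Gamma'(q_M)=1$. Then $q=q_M$, $m<1$, and
\[
\lim_{\delta\downarrow0}\frac{I(q_M+\delta)}{\delta^3}=\frac{2\beta^4(1-m)^2}{3(4-m^2)},\qquad
\lim_{\eps\downarrow0}\frac{\Lambda'(\eps)-q_M}{\sqrt\eps}=\frac{\sqrt{4-m^2}}{\sqrt2\,\beta^2(1-m)}.
\]
The hypothesis holds whenever $\mu_P$ is not a Dirac measure, and then $m=1-\mu_P(\{q_M\})$.
\end{theorem}

The last sentence is the only place where our proofs use \cite{Lop1,Lop2}. The theorem also applies on the de Almeida--Thouless line, with $m$ given by \eqref{eq:mkappa}.

\begin{example}[the critical point]
For the SK model with $\beta=1$ and $h=0$, we have $\mu_P=\delta_0$, $\Gamma'(0)=1$ and $m=0$. Hence $I(\delta)\sim\delta^3/6$.
\end{example}

\begin{example}[the SK model without field]
Let $\beta>1$ and $h=0$. By \cite[Theorem 1.2]{Lop1}, $m<\min(2-\sqrt2,\,2\beta^2q_M)$. The constant in the cubic law is therefore of order $\beta^4$ at all temperatures. As $\beta\downarrow1$, we have $\mu_P\to\delta_0$, which forces $q_M\to0$ and $m\to0$. The constant then tends to the value $1/6$ of $(P3)$.
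\end{example}

Our results concern typical samples of the disorder and the upper edge of the support. We do not treat the tail of the disorder-averaged overlap law, nor the lower edge of the support in an external field.

The paper proceeds as follows. Section \ref{sec:pde} collects stability and convexity properties of the Parisi PDE. In Section \ref{sec:coupled} we prove the infrared bound and use it to restrict Panchenko's formula to paths of rank one. Section \ref{sec:edge} analyzes the minimizer $\alpha_\tau$ for $\tau$ close to $q$. The three theorems are proved in Section \ref{sec:proofs}, and two routine proofs are left to the Appendix. Throughout, $c$ and $K$ denote positive constants that may depend on $\xi$ and $h$ and may change from line to line.

\section{The Parisi PDE and its stability}\label{sec:pde}

We will need \eqref{eq:pde} on intervals $[0,T]$, with various terminal data and with coefficients that are not monotone, as in \cite{EMS}. Call $f$ \emph{admissible} if it is smooth and $|f|_k:=\max_{1\leq j\leq k}\|f^{(j)}\|_\infty$ is finite for all $k$. When $\alpha$ is a step function, the equation with $\Phi(T,\cdot)=f$ is solved by the Cole--Hopf transformation. The solution for general $\alpha\in\mathcal B$ is obtained by approximation in $L^1$. The proof of the next proposition is given in the Appendix.

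\begin{proposition}\label{prop:stab}
Let $\alpha,\tilde\alpha\in\mathcal B$, let $f,\tilde f$ be admissible, and let $T\leq1$. Denote by $\Phi,\tilde\Phi$ the corresponding solutions on $[0,T]$, and by $X,\tilde X$ their diffusions, driven by the same Brownian motion. Put $w(t)=\int_t^T\xi''(\tilde\alpha-\alpha)\,ds$.
\begin{itemize}
\item[$(i)$] The $x$-derivatives of $\Phi$ are continuous, and $\sup_t|\Phi(t,\cdot)|_k$ is bounded in terms of $\xi$, $k$ and $|f|_k$.
\item[$(ii)$] For $k\geq1$, with a constant depending only on $\xi$, $k$, $|f|_{k+2}$ and $|\tilde f|_{k+2}$,
\[
\sup_t|\tilde\Phi(t,\cdot)-\Phi(t,\cdot)|_k+\sup_t\|\tilde X_t-X_t\|_{L^2}\leq K\left(\|w\|_\infty+|\tilde f-f|_k\right).
\]
\item[$(iii)$] With derivatives evaluated at $(t,X_t)$,
\[
\tilde\Phi(0,h)-\Phi(0,h)=\e(\tilde f-f)(X_T)+\frac12\int_0^T\xi''\,\e\left[(\tilde\alpha-\alpha)(\partial_x\tilde\Phi)^2+\alpha(\partial_x\tilde\Phi-\partial_x\Phi)^2\right]dt.
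\]
\end{itemize}
\end{proposition}

Write $M_t=\partial_x\Phi(t,X_t)$, $C_t=\partial_x^2\Phi(t,X_t)$ and $D_t=\partial_x^3\Phi(t,X_t)$. It\^o's formula gives
\begin{equation}\label{eq:ito}
dM_t=\sqrt{\xi''}\,C_t\,dW_t,\qquad dC_t=-\xi''\alpha C_t^2\,dt+\sqrt{\xi''}\,D_t\,dW_t.
\end{equation}
It also shows that the expectation of any polynomial in the $x$-derivatives is Lipschitz in $t$, uniformly in $\alpha$. Consequently,
\begin{equation}\label{eq:Gamma}
\Gamma_\alpha'=\xi''\e C_t^2,\qquad \Gamma_\alpha''=\gamma_{1,\alpha}-\alpha\gamma_{2,\alpha}\quad\text{a.e.},
\end{equation}
where the functions
\[
\gamma_{1,\alpha}(t)=\xi'''(t)\e C_t^2+\xi''(t)^2\e D_t^2,\qquad \gamma_{2,\alpha}(t)=2\xi''(t)^2\e C_t^3
\]
are Lipschitz. These formulas are due to Auffinger and Chen \cite[Proposition 3]{ACprop}.

We next record the optimality conditions; compare \cite{TalPM,ACprop,WKChen,JT}. Define
\[
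V_\alpha(t)=\int_t^1\xi''(s)(\Gamma_\alpha(s)-s)\,ds.
\]
By Proposition \ref{prop:stab}$(ii)$ and $(iii)$, the derivative of $\PP$ at $\alpha$ in the direction $\tilde\alpha-\alpha$ is
\begin{equation}\label{eq:deriv}
\frac12\int_0^1\xi''(\tilde\alpha-\alpha)(\Gamma_\alpha(t)-t)\,dt.
\end{equation}
Each $\alpha\in\mathcal A_\tau$ agrees a.e.\ on $[0,\tau)$ with the distribution function of a unique measure $\rho$ of mass $2$ on $[0,\tau]$. For $\alpha,\tilde\alpha\in\mathcal A_\tau$, the quantity \eqref{eq:deriv} equals $\frac12\int V_\alpha\,d(\tilde\rho-\rho)$. A minimizer of $\PP$ on $\mathcal A_\tau$ exists by Helly's theorem, and it therefore satisfies
\begin{equation}\label{eq:opt}
\supp\rho\subset\operatorname*{argmin}_{[0,\tau]}V_\alpha.
\end{equation}
In the same way, $\mu_P$ is supported by the minimizers of $V:=V_{\alpha_P}$ on $[0,1]$. Since $V'=\xi''(t)(t-\Gamma(t))$ and $0\leq\Gamma<1$, every such minimizer $t$ satisfies
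\begin{equation}\label{eq:contact}
t<1,\qquad\Gamma(t)=t,\qquad\Gamma'(t)\leq1.
\end{equation}

The following is a quantitative form of the convexity argument in \cite{ACunique}. In particular, it gives the uniqueness of $\alpha_\tau$ up to null sets.

\begin{proposition}\label{prop:convex}
For $\alpha,\tilde\alpha\in\mathcal B$, let $w(t)=\int_t^1\xi''(\tilde\alpha-\alpha)\,ds$ and $\|w\|^2=h^2w(0)^2+\int_0^1\xi''w^2\,dt$. Then
\[
\PP(\tilde\alpha)\geq\PP(\alpha)+\frac12\int_0^1\xi''(\tilde\alpha-\alpha)(\Gamma_\alpha(t)-t)\,dt+c\|w\|^2.
\]
\end{proposition}

\begin{proof}
Let $X,M,C$ correspond to $\alpha$, let $f=\log2\cosh$, and put $Y_t=\int_0^t\xi''(\tilde\alpha-\alpha)M_s\,ds$. The process $\Phi_{\tilde\alpha}(t,X_t+Y_t)$ has drift
\[
\xi''\tilde\alpha\Bigl(M\partial_x\Phi_{\tilde\alpha}-\frac12(\partial_x\Phi_{\tilde\alpha})^2\Bigr)\leq\frac12\xi''\tilde\alpha M^2.
\]
Hence, with $Y=Y_1$,
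\[
\Phi_{\tilde\alpha}(0,h)\geq\e f(X_1+Y)-\frac12\int_0^1\xi''\tilde\alpha\Gamma_\alpha\,dt,
\]
and equality holds when $\tilde\alpha=\alpha$. Since $|M|\leq1$, the variable $Y$ is bounded, and so
\[
f(X_1+Y)\geq f(X_1)+M_1Y+cY^2e^{-2|X_1|}.
\]
The martingale property gives $\e M_1Y=\int\xi''(\tilde\alpha-\alpha)\Gamma_\alpha\,dt$. It remains to show that $\e Y^2e^{-2|X_1|}\geq c\|w\|^2$.

Integration by parts gives $Y=w(0)M_0+\int_0^1w\,dM$. By \eqref{eq:ito}, $C_t\geq\e(\sech^2X_1|X_t)$. As the drift of $X$ is bounded, it follows that $\e C_t^2\geq c$ and that $\partial_x^2\Phi_\alpha(0,x)\geq c$ for $|x|\leq|h|$. Since $\Phi_\alpha$ is even in $x$, we get $c|h|\leq|M_0|\leq K|h|$. The It\^o isometry and the Burkholder--Davis--Gundy inequality now yield $\e Y^2\geq c\|w\|^2$ and $\e Y^4\leq K\|w\|^4$. We conclude by H\"older's inequality,
\[
\e Y^2\leq(\e Y^2e^{-2|X_1|})^{1/2}(\e Y^4)^{1/4}(\e e^{4|X_1|})^{1/4}.\qedhere
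\]
\end{proof}

\section{The free energy of two coupled replicas}\label{sec:coupled}

We will perturb a pair of replicas in the direction of their difference $d=\sigma^1-\sigma^2$. Let $Y(d)=N^{-1/2}\sum_{i,j}g'_{ij}d_id_j$, where the $g'_{ij}$ are new independent standard Gaussian variables. For $s\geq0$, set
\[
H_{N,s}=\sum_{a=1}^2\Bigl(H_N(\sigma^a)+h\sum_i\sigma_i^a\Bigr)+\sqrt sY(d)-\frac s2\e Y(d)^2
\]
and
\[
F_{2,s}(u)=\lim_{\eta\downarrow0}\limsup_{N\to\infty}\frac1N\e\log\sum_{|R-u|<\eta}\exp H_{N,s},\qquad F_2=F_{2,0}.
\]
These functions are upper semicontinuous on $[-1,1]$, and $F_{2,s}\leq F_2$ by Jensen's inequality.

A \emph{path} is a step function $y$ on $[0,1)$ with values in the positive semidefinite $2\times2$ matrices, nondecreasing in the matrix order. Write $y=y_j$ on $[\zeta_j,\zeta_{j+1})$, where $0=\zeta_0<\dots<\zeta_{k+1}=1$. Let $g_0,\dots,g_k$ be independent centered Gaussian vectors with covariances $y_j-y_{j-1}$, where $y_{-1}=0$. For $\nu\in\R$, define
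\[
Z_{k+1}=\log\sum_{\sigma\in\{-1,1\}^2}\exp\Bigl(\sigma\cdot\sum_{j=0}^kg_j-\frac12\sigma\cdot y_k\sigma+h(\sigma_1+\sigma_2)+\nu\sigma_1\sigma_2\Bigr),
\]
then $Z_j=\zeta_j^{-1}\log\e_{g_j}\exp\zeta_jZ_{j+1}$ for $1\leq j\leq k$, and finally $\Psi(y,\nu)=\e Z_1$. The function $\Psi(\cdot,\nu)$ is Lipschitz in the $L^1$ norm, uniformly in $\nu$, by the usual Gaussian interpolation \cite{Guerra,PanVec}. For $2\times2$ matrices, put $\Delta(B)=B_{11}+B_{22}-B_{12}-B_{21}$ and
\[
\Theta_s(y)=\max_{B\in[-1,1]^{2\times2}}\Bigl\{\sum_{a,b}\bigl(y_{ab}B_{ab}-\xi(B_{ab})\bigr)-s\Delta(B)^2\Bigr\}.
\]
If $A$ has entries in $[-1,1]$ and $\xi'$ acts entrywise, then $\Theta_0(\xi'(A))=\sum_{a,b}\theta(A_{ab})$. Since $\xi$ is strictly convex, $B=A$ is the only maximizer. Set
\[
\mathcal Q_s(y,\nu,u)=\Psi(y,\nu)-\nu u+\xi(u)+\xi(1)+\frac12\int_0^1\Theta_s(y(z))\,dz.
\]

Panchenko's theorem \cite[Theorem 2 and Lemma 2]{PanVec}, applied to spins in $\{-1,1\}^2$, reads as follows. The $\limsup$ in the definition of $F_2$ may be replaced by $\liminf$, and
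\begin{equation}\label{eq:pan}
F_2(u)=\inf\Bigl\{\mathcal Q_0(\xi'(\pi),\nu,u):\ \nu\in\R,\ \pi\text{ a path},\ \pi\leq\begin{pmatrix}1&u\\u&1\end{pmatrix}\Bigr\}.
\end{equation}
In the notation of \cite{PanVec}, $\nu=\lambda_{1,2}+\xi'(u)$, the diagonal multipliers cancel, and $h$ is absorbed into the reference measure. The next lemma is a standard consequence (compare \cite{BJ}) and is proved in the Appendix.

\begin{lemma}\label{lem:ldp}
The limits \eqref{eq:ILambda} exist, and
\[
I(u)=2F-\max_{v\geq u}F_2(v),\qquad 2F+\Lambda(\eps)=\max_v\,(\eps v+F_2(v)).
\]
In particular, $q$ is the largest maximizer of $F_2$. If $\eps$ is regular, then $u=\Lambda'(\eps)$ is the unique maximizer of $\eps v+F_2(v)$, and $I(u)=2F-F_2(u)=\eps u-\Lambda(\eps)$.
\end{lemma}

Note that $q\geq0$, because $\la R\ra\geq0$. We need Guerra's bound for the perturbed model and for arbitrary paths. The form below is familiar from the Hamilton--Jacobi approach \cite{CM}.

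\begin{lemma}\label{lem:guerra}
For all $s\geq0$, $u\in[-1,1]$, $\nu\in\R$ and all paths $y$, we have $F_{2,s}(u)\leq\mathcal Q_s(y,\nu,u)$.
\end{lemma}

\begin{proof}
Let $(v_\omega)$ be the Ruelle cascade with parameters $\zeta_1,\dots,\zeta_k$. Let $g^i(\omega)$, $i\leq N$, be independent $\R^2$-valued Gaussian fields with covariance $y_{\omega\wedge\omega'}$. Put
\[
L_1=H_N(\sigma^1)+H_N(\sigma^2)+\sqrt sY(d),\qquad L_0=\sum_i(\sigma_i^1,\sigma_i^2)\cdot g^i(\omega),
\]
and $L_t=\sqrt tL_1+\sqrt{1-t}L_0$. Consider
\[
\varphi(t)=\frac1N\e\log\sum_\omega v_\omega\sum_{|R-u|<\eta}\exp\Bigl(L_t-\frac12\e L_t^2+h\sum_i(\sigma_i^1+\sigma_i^2)\Bigr).
\]
Let $B$ be the matrix of overlaps between two pairs sampled from the corresponding Gibbs measure. The covariance of $Y$ is $N\Delta(B)^2$, so Gaussian integration by parts gives
\[
\varphi'(t)=\frac12\e\Bigl\la\sum_{a,b}\bigl((y_{\omega\wedge\omega'})_{ab}B_{ab}-\xi(B_{ab})\bigr)-s\Delta(B)^2\Bigr\ra_t\leq\frac12\int_0^1\Theta_s(y(z))\,dz.
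\]
Here we used that $\omega\wedge\omega'=j$ with probability $\zeta_{j+1}-\zeta_j$ under $\e\la\cdot\ra_t$; see \cite[Chapter 14]{TalBook}. Inserting the multiplier $\nu$ and dropping the constraint gives $\varphi(0)\leq\Psi(y,\nu)-\nu u+|\nu|\eta$. Finally, $H_N(\sigma^1)+H_N(\sigma^2)$ has variance $2N(\xi(1)+\xi(R))$. Hence $\varphi(1)+\xi(1)+\xi(u)$ is within $K\eta$ of the constrained free energy of $H_{N,s}$.
\end{proof}

We now evaluate $\mathcal Q_0$ on multiples of the all-ones matrix $J$. The function
\[
\psi_\nu(t,x)=\frac12\log\sum_{\sigma\in\{-1,1\}^2}e^{x(\sigma_1+\sigma_2)+(\nu-\xi'(t))\sigma_1\sigma_2}+\frac{\xi'(1)-\xi'(t)}2
\]
solves \eqref{eq:pde} with $\alpha\equiv2$. Let $\mathcal M$ be the set of distribution functions of measures of mass $2$ on $[0,1]$. For $\alpha\in\mathcal M$, let $\Phi_{\alpha,\nu}$ solve \eqref{eq:pde} with terminal datum $\psi_\nu(1,\cdot)$, and put
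\[
S(\alpha,\nu)=\Phi_{\alpha,\nu}(0,h)-\frac12\int_0^1\alpha\theta'\,dt+\frac{\theta(1)}2.
\]
Suppose that $y=\xi'(r)J$ for a nondecreasing step function $r:[0,1)\to[0,1]$, and let $\alpha(t)$ be twice the Lebesgue measure of $\{r\leq t\}$. Then $Z_{k+1}=2\psi_\nu(r_k,x)-\xi'(1)$, where $r_k$ is the last value of $r$ and $x$ is the total field common to both spins. The recursion for $Z_j/2$ is the Cole--Hopf solution of \eqref{eq:pde}, so $\Psi(y,\nu)=2\Phi_{\alpha,\nu}(0,h)-\xi'(1)$. Also, $\frac12\int\Theta_0(y)\,dz=2\theta(1)-\int\alpha\theta'\,dt$. Thus $\mathcal Q_0(y,\nu,u)=2S(\alpha,\nu)-\nu u+\xi(u)$. By Lemma \ref{lem:guerra} and continuity,
\begin{equation}\label{eq:scalarbound}
F_2(u)\leq2S(\alpha,\nu)-\nu u+\xi(u),\qquad\alpha\in\mathcal M,\ \nu\in\R.
\end{equation}

Suppose next that $\alpha\in\mathcal M$ equals $2$ on $[\tau,1]$. Let $\alpha^\circ\in\mathcal A_\tau$ be the function that agrees with $\alpha$ on $[0,\tau)$. For $\nu=\xi'(\tau)$, we have $\psi_\nu(\tau,\cdot)=\Phi_{\alpha^\circ}(\tau,\cdot)$ and $2\partial_\nu\psi_\nu(\tau,x)=\tanh^2x$. Proposition \ref{prop:stab} with $T=\tau$ therefore gives, for $|\lambda|\leq1$,
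\begin{equation}\label{eq:SP}
2S(\alpha,\xi'(\tau)+\lambda)=2\PP(\alpha^\circ)+\theta(\tau)+\lambda\Gamma_{\alpha^\circ}(\tau)+O(\lambda^2).
\end{equation}

The main result of this section is that \eqref{eq:scalarbound} is sharp at the overlaps selected by an attractive coupling.

\begin{proposition}\label{prop:rank}
Let $\eps$ be regular with $u=\Lambda'(\eps)<1$. Then equality holds in \eqref{eq:scalarbound} for $\nu=\eps+\xi'(u)$ and some $\alpha\in\mathcal M$.
\end{proposition}

The proof relies on two properties of the probability measure $\la\cdot\ra_\eps$ proportional to $G_N(\sigma^1)G_N(\sigma^2)e^{\eps\sigma^1\cdot\sigma^2}$. The first is the Gaussian domination of Fr\"ohlich, Simon and Spencer \cite{FSS}, applied to the single bond that joins the two replicas.

\begin{lemma}\label{lem:IR}
\begin{itemize}
\item[$(i)$] For $\eps>0$ and $a\in\R^N$, we have $\la e^{a\cdot d}\ra_\eps\leq e^{|a|^2/(2\eps)}$.
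\item[$(ii)$] For $0\leq\eps_1<\eps_2$, we have $\Lambda'(\eps_2)-\Lambda'(\eps_1)\geq(1-\Lambda'(\eps_2))^2(\eps_2-\eps_1)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g$ be a standard Gaussian vector in $\R^N$, and let $\hat G$ be the Fourier transform of $G_N$. For $b\in\R^N$,
\[
\la e^{-\eps|d-b|^2/2}\ra=\e_g\,|\hat G(\sqrt\eps g)|^2e^{-i\sqrt\eps g\cdot b}\leq\la e^{-\eps|d|^2/2}\ra.
\]
Since $|d|^2=2N-2\sigma^1\cdot\sigma^2$, this says that $\la e^{\eps b\cdot d}\ra_\eps\leq e^{\eps|b|^2/2}$, which is $(i)$.

For $(ii)$, write $e^{\eps\sigma^1\cdot\sigma^2}=e^{-\eps N}\e_g\exp(\sqrt\eps g\cdot(\sigma^1+\sigma^2))$. This exhibits $\la\cdot\ra_\eps$ as a mixture of laws under which $\sigma^1,\sigma^2$ are i.i.d. Under such a law, with mean $\bar\sigma$ and covariance $\Sigma$,
\[
\operatorname{Var}(\sigma^1\cdot\sigma^2)\geq\operatorname{tr}\Sigma^2\geq N^{-1}(\operatorname{tr}\Sigma)^2=N(1-|\bar\sigma|^2/N)^2.
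\]
The average of $|\bar\sigma|^2/N$ over the mixture is $\la R\ra_\eps$. By Jensen's inequality, the function $\Lambda_N(\eps)=N^{-1}\e\log\la e^{\eps NR}\ra$ satisfies $\Lambda_N''\geq(1-\Lambda_N')^2$ for $\eps\geq0$. Letting $N\to\infty$ gives $(ii)$ at regular points. The general case follows from the right continuity of $\Lambda'$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:rank}]
\emph{Step 1: a small perturbation has no effect.} Let $s=\eps/16$ and $\mathcal Z_s=\sum\exp(H_{N,s}+\eps NR)$, where the sum is over all pairs. If $\e'$ denotes the expectation in $(g'_{ij})$, then
\[
\e'\mathcal Z_s=\mathcal Z_0,\qquad\e'\mathcal Z_s^2=\mathcal Z_0^2\,\la\exp(s(d\cdot d')^2/N)\ra_\eps,
\]
where $d'$ is an independent copy of $d$. Fix $d'$ and note that $|d'|^2\leq4N$. With $g$ standard Gaussian, Lemma \ref{lem:IR}$(i)$ bounds the average over $d$ by
\[
\e_g\la\exp(g\sqrt{2s/N}\,d\cdot d')\ra_\eps\leq\e_g\exp(4sg^2/\eps)=\sqrt2.
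\]
By the Paley--Zygmund inequality, $\mathcal Z_s\geq\mathcal Z_0/2$ with probability at least $1/6$. Both $\log\mathcal Z_s$ and $\log\mathcal Z_0$ have variance $O(N)$, so $\e\log\mathcal Z_s\geq\e\log\mathcal Z_0-O(\sqrt N)$. Covering $[-1,1]$ by finitely many small intervals, we obtain
\[
\max_v\,(\eps v+F_{2,s}(v))\geq2F+\Lambda(\eps)=\max_v\,(\eps v+F_2(v)).
\]
Since $F_{2,s}\leq F_2$ and the right side has the unique maximizer $u$, we conclude that $F_{2,s}(u)=F_2(u)$.

\emph{Step 2: optimal paths have rank one.} Let $(\pi_n,\nu_n)$ be a minimizing sequence in \eqref{eq:pan}. By Step 1 and Lemma \ref{lem:guerra},
\[
0\leq\frac12\int_0^1(\Theta_0-\Theta_s)(\xi'(\pi_n(z)))\,dz\leq\mathcal Q_0(\xi'(\pi_n),\nu_n,u)-F_2(u)\longrightarrow0.
\]
Consider the compact set of positive semidefinite matrices $A$ with entries in $[-1,1]$. On this set, $(\Theta_0-\Theta_s)(\xi'(A))$ is continuous and nonnegative. It vanishes only if $\Delta(A)=0$, because $B=A$ is the only maximizer for $\Theta_0$. For positive semidefinite $A$, the equation $\Delta(A)=0$ means that $A$ is a multiple of $J$.

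Let $r_n(z)$ be the average of the four entries of $\pi_n(z)$. This is a nondecreasing step function with values in $[0,1]$, and we have just shown that $\pi_n-r_nJ\to0$ in $L^1$. Therefore $\mathcal Q_0(\xi'(r_n)J,\nu_n,u)\to F_2(u)$, and the infimum of the right side of \eqref{eq:scalarbound} equals $F_2(u)$. Since $2S(\alpha,\nu)\geq|\nu|-K$ and $0\leq u<1$, the infimum is attained at some $(\alpha,\nu)$.

\emph{Step 3: the value of $\nu$.} Let $\eps'$ be regular and close to $\eps$, and let $u'=\Lambda'(\eps')$. By Lemma \ref{lem:ldp} and by \eqref{eq:scalarbound} at $u'$,
\[
-\eps'(u'-u)\leq F_2(u')-F_2(u)\leq-\nu(u'-u)+\xi(u')-\xi(u).
\]
By Lemma \ref{lem:IR}$(ii)$, $u'-u$ is nonzero and has the sign of $\eps'-\eps$. Also $u'\to u$ as $\eps'\to\eps$. Dividing by $u'-u$ and taking the limit from both sides gives $\nu=\eps+\xi'(u)$.
\end{proof}

\section{The Parisi functional near the Edwards--Anderson parameter}\label{sec:edge}

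We first locate $q$. Write $\gamma_1=\gamma_{1,\alpha_P}(q)$ and $\gamma_2=\gamma_{2,\alpha_P}(q)$.

\begin{lemma}\label{lem:q}
We have $q\geq q_M$, and $q$ minimizes $V$ on $[0,1]$. If $\Gamma'(q)=1$, then $m=\gamma_1/\gamma_2\in[\mu_P([0,q)),1]$ and
\begin{equation}\label{eq:kappa}
\kappa=\frac{\xi''(q)\gamma_2(1-m)^2}{2(2-m)}.
\end{equation}
\end{lemma}

\begin{proof}
Suppose first that $\beta_p\neq0$ for all even $p$. Then the even moments of $R$ under $\e\la\cdot\ra$ converge to those of $\mu_P$ \cite{TalPM,PanDiff}. For $v<q_M$, it follows that $\e G_N^{\otimes2}(|R|\geq v)$ stays bounded away from zero. All moments $\la R^k\ra$ are nonnegative, so for $\eps>0$,
\[
\la e^{\eps NR}\ra\geq\la\cosh\eps NR\ra\geq\tfrac12e^{\eps Nv}G_N^{\otimes2}(|R|\geq v).
\]
Gaussian concentration then gives $\Lambda(\eps)\geq\eps q_M$. A general $\xi$ is a limit of such mixtures. Along the approximation, $\Lambda(\eps)$ converges, and the Parisi measures converge weakly by uniqueness. As $q_M$ is lower semicontinuous under weak convergence, the inequality persists. Thus $q\geq q_M$.

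If $q=0$, then $\mu_P=\delta_0$ and $q$ minimizes $V$. If $q>0$, then \eqref{eq:scalarbound} and \eqref{eq:SP} with $u=\tau=q$ and $\lambda=0$ give $2F=F_2(q)\leq2\PP(\alpha)$ for all $\alpha\in\mathcal A_q$. So $\alpha_P$ minimizes $\PP$ on $\mathcal A_q$. The corresponding measure of mass $2$ is $\mu_P+\delta_q$. By \eqref{eq:opt}, $V(q)=\min_{[0,q]}V=\min_{[0,1]}V$.

Now let $\Gamma'(q)=1$. Then $\xi''(q)>0$ and $\gamma_2>0$. By \eqref{eq:Gamma} and \eqref{eq:contact},
\begin{equation}\label{eq:taylor}
\Gamma(t)-t=\frac{(t-q)^2}2\times
\begin{cases}\gamma_1-\gamma_2+o(1),&t\downarrow q,\\ \gamma_1-\mu_P([0,q))\gamma_2+o(1),&t\uparrow q.\end{cases}
\end{equation}
Since $q$ minimizes $V$, the first coefficient is nonpositive and the second, when $q>0$, is nonnegative. Hence $\mu_P([0,q))\leq\gamma_1/\gamma_2\leq1$.

For $t\geq q_M$, the function $\Phi_{\alpha_P}(t,\cdot)$ equals $\log2\cosh$ up to a constant. Thus $C_q=\sech^2X_q$ and $D_q^2=4(C_q^2-C_q^3)$, which shows that $m=\gamma_1/\gamma_2$. Using $\xi''(q)\e C_q^2=1$, we also get $\gamma_1=\xi'''(q)/\xi''(q)+4\xi''(q)-2\gamma_2$. Therefore $(2+m)\xi''(q)\gamma_2=\xi'''(q)+4\xi''(q)^2$, and \eqref{eq:kappa} follows.
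\end{proof}

The next proposition is the source of the constant $\kappa$. It rests on the following description of $\alpha_\tau$. Beyond $q$, it stays near the value $m$, for which $\Gamma''$ vanishes to leading order, and then jumps to $2$. The jump is placed so that the solution of the PDE at time $q$ is unchanged to first order.

\begin{proposition}\label{prop:edge}
Suppose that $\Gamma'(q)=1$. If $\delta=\tau-q>0$ is small and $\Gamma_{\alpha_\tau}(\tau)<\tau$, then
\[
\tau-\Gamma_{\alpha_\tau}(\tau)=\frac{\gamma_2(1-m)^2}{2(2-m)}\,\delta^2+O(\delta^{7/3}).
\]
\end{proposition}

\begin{proof}
\emph{Step 1: a trial function.} Define $\bar r\in(q,\tau]$ by
\[
(1-m)(\xi'(\bar r)-\xi'(q))=\xi'(\tau)-\xi'(\bar r).
\]
Since $\xi''(q)>0$,
\begin{equation}\label{eq:rbar}
\tau-\bar r=\frac{1-m}{2-m}\,\delta+O(\delta^2),\qquad\bar r-q\geq\frac\delta3.
\end{equation}
Let $\bar\alpha$ equal $\alpha_P$ on $[0,q)$, $m$ on $[q,\bar r)$, $2$ on $[\bar r,\tau)$, and $1$ on $[\tau,1]$. By Lemma \ref{lem:q}, $\bar\alpha\in\mathcal A_\tau$. Its measure $\bar\rho$ is supported by $\supp\mu_P\cup\{q,\bar r\}$, and $\int_q^\tau\xi''(\bar\alpha-1)\,dt=0$.

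Write $\Phi=\Phi_{\alpha_P}$, $\bar\Phi=\Phi_{\bar\alpha}$ and $\bar\Gamma=\Gamma_{\bar\alpha}$. By Proposition \ref{prop:stab}$(ii)$, all $x$-derivatives of $\bar\Phi-\Phi$ are $O(\delta)$. The two solutions agree at time $\tau$, and $\partial_x\Phi=\tanh x$ on $[q,\tau]$. Integrating \eqref{eq:pde} over $[q,\tau]$ gives
\[
\bar\Phi(q,x)-\Phi(q,x)=\frac{\tanh^2x}2\int_q^\tau\xi''(\bar\alpha-1)\,dt+O(\delta^2)=O(\delta^2),
\]
and the same estimate holds for each $x$-derivative. We now apply Proposition \ref{prop:stab}$(ii)$ with $T=q$. Since both solutions are even in $x$, we obtain
\begin{equation}\label{eq:below}
|\bar\Gamma(0)-\Gamma(0)|\leq K|h|\delta^2,\qquad|\bar\Gamma'(t)-\Gamma'(t)|\leq K\xi''(t)\delta^2\quad(0\leq t\leq q).
\end{equation}
On $[q,\tau]$, the same proposition and Lipschitz continuity in $t$ give $\gamma_{i,\bar\alpha}(t)=\gamma_i+O(\delta)$. By \eqref{eq:Gamma}, $\bar\Gamma''=(m-\bar\alpha)\gamma_2+O(\delta)$ there. Hence
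\begin{equation}\label{eq:above}
\bar\Gamma'(t)=1-(2-m)\gamma_2(t-\bar r)_++O(\delta^2)\quad(q\leq t\leq\tau).
\end{equation}

\emph{Step 2: the minimizer is close to the trial function.} Define
\[
\phi(t)=\begin{cases}\Gamma(t)-t,&0\leq t\leq q,\\-\frac12(2-m)\gamma_2(t-\bar r)_+^2,&q\leq t\leq\tau,\end{cases}
\qquad E(t)=\bar\Gamma(t)-t-\phi(t).
\]
By \eqref{eq:below} and \eqref{eq:above}, $|E(0)|\leq K|h|\delta^2$ and $|E'|\leq K\xi''\delta^2$ on $[0,\tau]$. The function $U(t)=\int_t^\tau\xi''\phi\,ds$ differs from $V$ by a constant on $[0,q]$, is constant on $[q,\bar r]$, and increases on $[\bar r,\tau]$. By Lemma \ref{lem:q}, it attains its minimum at every point of $\supp\bar\rho$.

Let $\rho$ be the measure of $\alpha_\tau$, and let $w(t)=\int_t^1\xi''(\alpha_\tau-\bar\alpha)\,ds$, so that $w(\tau)=0$. Then
\[
\int_0^\tau\xi''(\alpha_\tau-\bar\alpha)(\bar\Gamma(t)-t)\,dt=\int U\,d(\rho-\bar\rho)+w(0)E(0)+\int_0^\tau wE'\,dt\geq-K\delta^2\|w\|.
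\]
Proposition \ref{prop:convex} gives
\[
0\geq\PP(\alpha_\tau)-\PP(\bar\alpha)\geq c\|w\|^2-K\delta^2\|w\|,
\]
so $\|w\|\leq K\delta^2$. As a function of $\xi'(t)$, $w$ is $2$-Lipschitz, and it vanishes at $t=1$. Therefore $\|w\|_\infty^3\leq6\|w\|^2$. Using Proposition \ref{prop:stab}$(ii)$ once more, we conclude that
\begin{equation}\label{eq:close}
\|w\|_\infty\leq K\delta^{4/3},\qquad\|\Gamma_{\alpha_\tau}'-\bar\Gamma'\|_\infty\leq K\delta^{4/3}.
\end{equation}

\emph{Step 3: a support point near $\bar r$.} Let $0<\ell<\delta/3$, and suppose that $\rho$ gives no mass to $(\bar r-\ell,\bar r+\ell)$. On this interval, the distribution function of $\rho$ is constant, while that of $\bar\rho$ has a single jump, of size $2-m\geq1$, at $\bar r$. The difference of these two functions is $\alpha_\tau-\bar\alpha$. On one half of the interval it is thus a constant of absolute value at least $1/2$, which forces $\xi''(q)\ell\leq4\|w\|_\infty$.

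By \eqref{eq:close}, there is consequently a point $s\in\supp\rho$ with $|s-\bar r|\leq K\delta^{4/3}$. By \eqref{eq:opt}, $s$ minimizes $V_{\alpha_\tau}$ on $[0,\tau]$. The assumption $\Gamma_{\alpha_\tau}(\tau)<\tau$ means that $V_{\alpha_\tau}'(\tau)>0$, so $s\neq\tau$. Hence $s\in(q,\tau)$ and $\Gamma_{\alpha_\tau}(s)=s$. From \eqref{eq:above} and \eqref{eq:close},
\[
\tau-\Gamma_{\alpha_\tau}(\tau)=\int_s^\tau(1-\Gamma_{\alpha_\tau}'(t))\,dt=\frac{(2-m)\gamma_2}2(\tau-\bar r)^2+O(\delta^{7/3}).
\]
Substituting \eqref{eq:rbar} finishes the proof.
\end{proof}

\section{Proofs of Theorems \ref{thm:scalar}, \ref{thm:main} and \ref{thm:SK}}\label{sec:proofs}

\subsection{Proof of Theorem \ref{thm:scalar}}

Let $(\alpha,\nu)$ be given by Proposition \ref{prop:rank}, so that $\nu=\xi'(\tau)$. This pair minimizes the right side of \eqref{eq:scalarbound}. In particular,
\begin{equation}\label{eq:dnu}
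2\partial_\nu S(\alpha,\nu)=u.
\end{equation}
Let $r$ be the largest point in the support of the measure with distribution function $\alpha$. It suffices to prove that $r\leq\tau$. Indeed, $\alpha$ then equals $2$ on $[\tau,1]$, and \eqref{eq:SP} shows that $\alpha^\circ$ minimizes $\PP$ on $\mathcal A_\tau$. By \eqref{eq:SP} and \eqref{eq:dnu}, $u=\Gamma_{\alpha_\tau}(\tau)$. Moreover,
\[
2F+\Lambda(\eps)=F_2(u)+\eps u=2\PP(\alpha_\tau)+\theta(\tau)-\theta(u).
\]

Suppose then that $r>\tau$, and put $\lambda=\nu-\xi'(r)<0$. Let $X$ be the diffusion of $\Phi_{\alpha,\nu}$, and note that $\Phi_{\alpha,\nu}(r,\cdot)=\psi_\nu(r,\cdot)$. Denote by $\la\cdot\ra_x$ the average on $\{-1,1\}^2$ with weights $e^{x(\sigma_1+\sigma_2)+\lambda\sigma_1\sigma_2}$, and let $b(x)=\la1_{\{\sigma_1\neq\sigma_2\}}\ra_x$. The argument for \eqref{eq:opt} and \eqref{eq:contact} applies to $S(\cdot,\nu)$ on $\mathcal M$. It shows that $r<1$ and $r=\e\la\sigma_1\ra_{X_r}^2$. By \eqref{eq:dnu} and Proposition \ref{prop:stab}$(iii)$, $u=\e\la\sigma_1\sigma_2\ra_{X_r}$. A direct computation gives $\la\sigma_1\sigma_2\ra_x-\la\sigma_1\ra_x^2=(e^{4\lambda}-1)b(x)^2$. Hence
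\begin{equation}\label{eq:ru}
r-u=(1-e^{4\lambda})\e b(X_r)^2\leq4|\lambda|\,\e b(X_r)^2.
\end{equation}
We claim that
\begin{equation}\label{eq:dstab}
4\xi''(r)\e b(X_r)^2\leq1.
\end{equation}
Granting this, we use $0\leq u<r$ and the monotonicity of $\xi''$ to deduce from \eqref{eq:ru} that
\[
\xi'(r)-\xi'(u)\leq\xi''(r)(r-u)\leq|\lambda|=\xi'(r)-\xi'(u)-\eps.
\]
This contradicts $\eps>0$.

To prove \eqref{eq:dstab}, we test the optimality of $\alpha$ against paths that separate the two replicas at the top level. Fix small $a,\eta>0$. Let $\alpha_\eta$ equal $\min(\alpha,2-2\eta)$ on $[0,r)$ and $2$ on $[r,1]$. Since $\alpha<2$ on $[0,r)$, we have $\|\alpha_\eta-\alpha\|_{L^1}=o(\eta)$. Let $r_\eta$ be the quantile function of $\alpha_\eta/2$, which equals $r$ on $(1-\eta,1)$. We apply Lemma \ref{lem:guerra} with $s=0$ to
\[
y(z)=\xi'(r_\eta(z))J+a1_{\{z\geq1-\eta\}}\begin{pmatrix}1&-1\\-1&1\end{pmatrix}.
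\]
If $\alpha$ is not a step function, we first approximate it on $[0,r)$.

The new Gaussian field enters at the level with parameter $1-\eta$, and we integrate it first. This gives $\Psi(y,\nu)=2\tilde\Phi(0,h)-\xi'(1)$, where $\tilde\Phi$ solves \eqref{eq:pde} on $[0,r]$ with coefficient $\alpha_\eta$ and
\[
\tilde\Phi(r,x)=\psi_\nu(r,x)+\frac{\log\e_gL(x,g)^{1-\eta}}{2(1-\eta)},\qquad L(x,g)=1+b(x)\left(e^{-2a}\cosh(2\sqrt ag)-1\right).
\]
Here $g$ is standard Gaussian, and $\e_gL=1$. Put $k(x)=\e_gL\log L$. The correction to $\psi_\nu(r,x)$ equals $-\eta k(x)/2+O(\eta^2)$ uniformly in $x$, and its derivatives are $O(\eta)$. By Proposition \ref{prop:stab}$(ii)$ and $(iii)$,
\[
2\tilde\Phi(0,h)=2\Phi_{\alpha,\nu}(0,h)-\eta\,\e k(X_r)+o(\eta).
\]
Let $\xi^*(v)=\max_{|t|\leq1}(vt-\xi(t))$ and $v=\xi'(r)$. Compared with the path of $\alpha$, the term $\frac12\int\Theta_0(y)\,dz$ increases by $\eta(\xi^*(v+a)+\xi^*(v-a)-2\xi^*(v))+o(\eta)$. Since $\mathcal Q_0(y,\nu,u)\geq F_2(u)$, with equality for the path of $\alpha$, letting $\eta\downarrow0$ yields
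\[
\e k(X_r)\leq\xi^*(v+a)+\xi^*(v-a)-2\xi^*(v)=\frac{a^2}{\xi''(r)}+o(a^2).
\]
Finally, $\e_g(L-1)^2=b^2(\cosh4a-1)$ and $\e_g|L-1|^3=O(a^3)$. Thus $k=4a^2b^2+O(a^3)$ uniformly in $x$. Letting $a\downarrow0$ proves \eqref{eq:dstab}. \qed

\subsection{Proof of Theorem \ref{thm:main}}

The first assertion follows from Lemma \ref{lem:q} and \eqref{eq:contact}. Below, $\eps$ is small and regular, and $u=\Lambda'(\eps)$. Then $u\downarrow q$ as $\eps\downarrow0$, and $u-q\geq c\eps$ by Lemma \ref{lem:IR}$(ii)$. Estimates for $\Lambda'$ at regular points extend to all points by right continuity.

We start with $(i)$. Apply \eqref{eq:scalarbound} and \eqref{eq:SP} with $\tau=u$ and $\alpha^\circ=\alpha_P$. This gives $F_2(u)\leq2F+\lambda(\Gamma(u)-u)+K\lambda^2$ for $|\lambda|\leq1$. We optimize in $\lambda$ and use $\Gamma'(q)<1$ to get
\[
c(u-q)^2\leq2F-F_2(u)=\eps u-\Lambda(\eps)\leq\eps(u-q).
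\]
Thus $c\eps\leq u-q\leq K\eps$, and $c\eps^2\leq I(u)\leq K\eps^2$ by Lemma \ref{lem:ldp}. Every small $\delta$ lies between two values of $u-q$ that are comparable to $\delta$. Since $I$ is nondecreasing, $(i)$ follows.

For $(ii)$, the bounds on $m$ are in Lemma \ref{lem:q}. Let $\tau$ be as in Theorem \ref{thm:scalar}. Then $\tau\downarrow q$ as $\eps\downarrow0$, and $\Gamma_{\alpha_\tau}(\tau)=u<\tau$. Proposition \ref{prop:edge} gives $\tau-u=O((\tau-q)^2)$, so $u-q\sim\tau-q$. Together with \eqref{eq:kappa}, it also gives
\[
\eps=\xi'(\tau)-\xi'(u)=\kappa(u-q)^2+O((u-q)^{7/3}).
\]
This proves the first limit. If $m<1$, then $\kappa>0$ and $\Lambda'(\eps)-q\sim\sqrt{\eps/\kappa}$. Integrating, $\Lambda(\eps)-q\eps\sim\frac23\eps^{3/2}/\sqrt\kappa$. By Lemma \ref{lem:ldp},
\[
I(u)=\eps(u-q)-(\Lambda(\eps)-q\eps)\sim\frac{\eps^{3/2}}{3\sqrt\kappa}\sim\frac\kappa3(u-q)^3.
\]
Regular points are dense, so every small $\delta$ lies between two values of $u-q$ of the form $\delta(1+o(1))$. The monotonicity of $I$ gives the second limit.

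In the situation of $(iii)$, we have $q=q_M$, and $\Gamma(t)=t$ along a sequence increasing to $q$. Hence $\Gamma'(q)=1$, and the second coefficient in \eqref{eq:taylor} vanishes, as in \cite[Theorem 2]{ACprop}. This means that $m=\mu_P([0,q))=1-\mu_P(\{q\})$. \qed

\subsection{Proof of Theorem \ref{thm:SK}}

Suppose that $\mu_P$ is not a Dirac measure. Then its support is a nondegenerate interval, by \cite[Theorem 1.1]{Lop1} for $h=0$ and \cite[Theorem 1.1]{Lop2} for $h>0$. So $\Gamma'(q_M)=1$ by \eqref{eq:contact}.

Now assume only that $\Gamma'(q_M)=1$. We will prove that
\begin{equation}\label{eq:concave}
\gamma_{1,\alpha_P}(t)-\gamma_{2,\alpha_P}(t)=\beta^4\e(4\sech^4X_t-6\sech^6X_t)<0,\qquad q_M\leq t\leq1.
\end{equation}
This implies that $\Gamma(t)<t$ on $(q_M,1]$. Hence $q=q_M$ by Theorem \ref{thm:main}, and $m<1$. All assertions then follow from Theorem \ref{thm:main}, with $\kappa=2\beta^4(1-m)^2/(4-m^2)$. The proof of \eqref{eq:concave} uses a Gaussian comparison and a factorization of the density of $X_t$; both devices appear in \cite{Lop1,Lop2,HBChen}. Write $\Phi=\Phi_{\alpha_P}$ and $Y_t=h+\beta W_t$.

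We first show that $h\leq\beta^2q_M$. If $q_M=0$, then $\Gamma(0)=0$, which forces $h=0$. Otherwise, let $v=\beta^2q_M$ and $\varphi=v\sech^4-\tanh^2$. The identities $\Gamma(q_M)=q_M$ and $\Gamma'(q_M)=1$ give $\e\varphi(X_{q_M})=0$. The function $\varphi$ is even and nonincreasing in $|x|$, and the heat flow preserves these properties. The drift of $X$ has the sign of $X$. Applying It\^o's formula to the backward heat flow of $\varphi$, we get $\e\varphi(X_{q_M})\leq\e\varphi(Y_{q_M})$. If $h\geq v$, it follows that
\[
0\leq\e\varphi(v+\sqrt vW_1)=c\int_0^\infty(v\sech^3x-\sinh x\tanh x)e^{-x^2/(2v)}\,dx.
\]
Integrating by parts replaces $v\sech^3x$ by $x\int_0^x\sech^3$, which is at most $x\tanh x$. The right side is therefore negative, a contradiction.

If $t=q_M=0$, then $X_t=0$ and \eqref{eq:concave} is clear. So let $t\geq q_M$ be positive. By Girsanov's theorem and \eqref{eq:pde}, the law of $X$ on $[0,t]$ has density
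\[
\exp\int_{[0,t]}\bigl(\Phi(t,Y_t)-\Phi(s,Y_s)\bigr)\,d\mu_P(s)
\]
with respect to the law of $Y$. Since $e^{\Phi(t,x)}$ is proportional to $\cosh x$, the density of $|X_t|$ is proportional to $\cosh^2(x)n(x)$, where
\[
n(x)=e^{-x^2/(2\beta^2t)}\,\frac{\cosh(hx/(\beta^2t))}{\cosh x}\;\e\Bigl[\exp\Bigl(-\int\Phi(s,|Y_s|)\,d\mu_P(s)\Bigr)\,\Big|\,|Y_t|=x\Bigr].
\]
The middle factor is nonincreasing on $[0,\infty)$, because $h\leq\beta^2t$.

The last factor is nonincreasing as well. Indeed, the transition kernel of $|Y|$ is a product of functions of one variable with a factor $\cosh(cxy)$, so it is totally positive of order two. For $s<s'$, the conditional law of $|Y_s|$ given $|Y_{s'}|=x$ is therefore stochastically increasing in $x$. Each $\Phi(s,\cdot)$ is nonnegative and nondecreasing on $[0,\infty)$. When the integral is replaced by a finite sum, the claim follows by induction from the Markov property. The general case follows by bounded convergence.

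Thus $n$ is strictly decreasing. The expectation in \eqref{eq:concave} is a positive multiple of
\[
\int_0^\infty(4-6\sech^2x)\sech^2(x)\,n(x)\,dx.
\]
The function $(4-6\sech^2x)\sech^2x$ has integral zero on $[0,\infty)$, and it changes sign once, from negative to positive. The integral above is therefore negative, which proves \eqref{eq:concave}. \qed

\section*{Appendix}

\begin{proof}[Proof of Proposition \ref{prop:stab}]
It is enough to consider step functions $\alpha,\tilde\alpha$. The estimates below are uniform in them, and they allow us to pass to $L^1$ limits. For step functions, the Cole--Hopf formula shows that all $x$-derivatives of positive order are bounded and continuous.

The maximum principle gives $|\partial_x\Phi|\leq\|f'\|_\infty$. Let $P_v$ be convolution with the centered Gaussian of variance $v$. For $j\geq1$, Duhamel's formula reads
\[
\partial_x^{j+1}\Phi(t,\cdot)=P_{\xi'(T)-\xi'(t)}f^{(j+1)}+\frac12\int_t^T\xi''\alpha\;\partial_xP_{\xi'(s)-\xi'(t)}\,\partial_x^j\bigl((\partial_x\Phi)^2\bigr)(s,\cdot)\,ds.
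\]
The operator $\partial_xP_v$ has norm at most $v^{-1/2}$ on $L^\infty$. Also, $\partial_x^j((\partial_x\Phi)^2)$ is the sum of $2\partial_x\Phi\,\partial_x^{j+1}\Phi$ and a polynomial in derivatives of lower order. Induction on $j$ and the singular Gronwall inequality, in the variable $\xi'(t)$, give $(i)$.

For $(ii)$, put $\mathsf b=\tilde\alpha(\partial_x\Phi+\partial_x\tilde\Phi)$ and $\mathcal L=\partial_t+\frac12\xi''(\partial_x^2+\mathsf b\,\partial_x)$. Subtracting the two equations gives $\mathcal L(\tilde\Phi-\Phi)=\frac12w'(\partial_x\Phi)^2$. So the function $\chi=\tilde\Phi-\Phi-\frac12w(\partial_x\Phi)^2$ satisfies $\chi(T,\cdot)=\tilde f-f$ and
\[
\mathcal L\chi=-\frac{w\xi''}2\left((\partial_x^2\Phi)^2+(\mathsf b-2\alpha\partial_x\Phi)\,\partial_x\Phi\,\partial_x^2\Phi\right).
\]
We differentiate this equation up to $k$ times and use $(i)$, the maximum principle and Gronwall's inequality. The result is $|\chi(t,\cdot)|_k\leq K(\|w\|_\infty+|\tilde f-f|_k)$, which bounds $\tilde\Phi-\Phi$. Next,
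\[
\tilde X_t-X_t=\int_0^t\xi''\tilde\alpha\left(\partial_x\tilde\Phi(s,\tilde X_s)-\partial_x\Phi(s,X_s)\right)ds+\int_0^t\xi''(\tilde\alpha-\alpha)M_s\,ds.
\]
The last term equals $w(0)M_0-w(t)M_t+\int_0^tw\,dM$, whose $L^2$ norm is at most $K\|w\|_\infty$. Gronwall's inequality completes the proof of $(ii)$.

Finally, the drift of $(\tilde\Phi-\Phi)(t,X_t)$ is $-\frac12\xi''[(\tilde\alpha-\alpha)(\partial_x\tilde\Phi)^2+\alpha(\partial_x\tilde\Phi-\partial_x\Phi)^2]$. Taking expectations gives $(iii)$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:ldp}]
The formula for $\Lambda$ follows from \eqref{eq:pan}, a finite covering of $[-1,1]$ and Gaussian concentration. Let $\mathcal Z(v)=\sum_{R\geq v}\exp H_{N,0}$. The same argument shows that almost surely, for each $\eta>0$,
\[
\limsup_{N\to\infty}\frac1N\log\mathcal Z(u)\leq\max_{v\geq u}F_2(v)\leq\liminf_{N\to\infty}\frac1N\log\mathcal Z(u-\eta).
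\]
A pair with $R\geq u-\eta$ can be turned into a pair with $R\geq u$ by flipping at most $\eta N/2+1$ coordinates of $\sigma^2$. This map is at most $e^{c(\eta)N}$-to-one, where $c(\eta)\to0$ as $\eta\downarrow0$. Each resulting increment of $H_N$ has variance at most $K\eta N$, and there are at most $4^N$ of them. By a union bound, almost surely for large $N$, the map changes $H_{N,0}$ by at most $K\sqrt\eta N$. Hence
\[
\log\mathcal Z(u-\eta)\leq\log\mathcal Z(u)+(c(\eta)+K\sqrt\eta)N,
\]
and the formula for $I$ follows.

The remaining assertions hold because $F_2$ is upper semicontinuous. The smallest and largest maximizers of $\eps v+F_2(v)$ are then the left and right derivatives of $\Lambda$ at $\eps$. If $\eps>0$ and $u$ is a maximizer, then $F_2(v)\leq F_2(u)$ for all $v\geq u$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AL} P.~M. Aronow and P.~Lopatto. Overlap structure of mixed even $p$-spin models. arXiv:2609.17442.

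\bibitem{ACprop} A.~Auffinger and W.-K. Chen. On properties of Parisi measures. \emph{Probab. Theory Related Fields} 161 (2015), 817--850.

\bibitem{ACunique} A.~Auffinger and W.-K. Chen. The Parisi formula has a unique minimizer. \emph{Comm. Math. Phys.} 335 (2015), 1429--1444.

\bibitem{BJ} G.~Ben Arous and A.~Jagannath. Spectral gap estimates in mean field spin glasses. \emph{Comm. Math. Phys.} 361 (2018), 1--52.

\bibitem{BFM} A.~Billoire, S.~Franz and E.~Marinari. On the tail of the overlap probability distribution in the Sherrington--Kirkpatrick model. \emph{J. Phys. A} 36 (2003). arXiv:cond-mat/0206224.

\bibitem{HBChen} H.-B. Chen. FRSB in the SK spin glass: convergence to full-interval support at zero temperature. arXiv:2607.18032.

\bibitem{CM} H.-B. Chen and J.-C. Mourrat. On the free energy of vector spin glasses with non-convex interactions. arXiv:2311.08980.

\bibitem{WKChen} W.-K. Chen. Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound. \emph{Ann. Probab.} 45 (2017), 3929--3966.

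\bibitem{DH} H.~Du and B.~Huang. Overlap distribution of the critical Sherrington--Kirkpatrick model. arXiv:2608.08752.

\bibitem{EMS} A.~El Alaoui, A.~Montanari and M.~Sellke. Optimization of mean-field spin glasses. \emph{Ann. Probab.} 49 (2021), 2922--2960.

\bibitem{FPV} S.~Franz, G.~Parisi and M.~A. Virasoro. The replica method on and off equilibrium. \emph{J. Phys. I France} 2 (1992), 1869--1880.

\bibitem{FSS} J.~Fr\"ohlich, B.~Simon and T.~Spencer. Infrared bounds, phase transitions and continuous symmetry breaking. \emph{Comm. Math. Phys.} 50 (1976), 79--95.

\bibitem{Guerra} F.~Guerra. Broken replica symmetry bounds in the mean field spin glass model. \emph{Comm. Math. Phys.} 233 (2003), 1--12.

\bibitem{JT} A.~Jagannath and I.~Tobasco. Some properties of the phase diagram for mixed $p$-spin glasses. \emph{Probab. Theory Related Fields} 167 (2017), 615--672.

\bibitem{Lop1} P.~Lopatto. Full replica symmetry breaking in the Sherrington--Kirkpatrick model. arXiv:2607.11756.

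\bibitem{Lop2} P.~Lopatto. Parisi measure of the Sherrington--Kirkpatrick model with external field. arXiv:2610.00127.

\bibitem{MPRRZ} E.~Marinari, G.~Parisi, F.~Ricci-Tersenghi, J.~J. Ruiz-Lorenzo and F.~Zuliani. Replica symmetry breaking in short-range spin glasses: theoretical foundations and numerical evidences. \emph{J. Stat. Phys.} 98 (2000), 973--1074.

\bibitem{PanDiff} D.~Panchenko. On differentiability of the Parisi formula. \emph{Electron. Commun. Probab.} 13 (2008), 241--247.

\bibitem{PanBook} D.~Panchenko. \emph{The Sherrington--Kirkpatrick Model}. Springer, 2013.

\bibitem{PanVec} D.~Panchenko. Free energy in the mixed $p$-spin models with vector spins. \emph{Ann. Probab.} 46 (2018), 865--896. arXiv:1512.04441.

\bibitem{TalPF} M.~Talagrand. The Parisi formula. \emph{Ann. of Math.} 163 (2006), 221--263.

\bibitem{TalPM} M.~Talagrand. Parisi measures. \emph{J. Funct. Anal.} 231 (2006), 269--286.

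\bibitem{TalBook} M.~Talagrand. \emph{Mean Field Models for Spin Glasses, Volume II}. Springer, 2011.

\end{thebibliography}

\end{document}
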